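\documentclass[12pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ro}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Self-similar blow-up for the fractional heat equation]{Self-similar blow-up and loss of uniqueness for the supercritical fractional heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Above the Sobolev exponent, the classical Fujita equation has non-constant self-similar blow-up profiles, which are found by ODE methods. We prove that such profiles exist for $u_t+(-\Delta)^su=u^p$, for every $s\in(0,1)$ and every $p>\frac{n+2s}{n-2s}$. Below the Joseph--Lundgren threshold there is an infinite sequence of radial ones. The same threshold decides whether the singular steady state can be smoothed out by a radial self-similar solution.

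The main tool is the Mellin transform. It turns the fractional Ornstein--Uhlenbeck and L\'evy Fokker--Planck equations with a Hardy potential into difference equations, for which we find a periodic quadratic invariant.

As a consequence, we obtain smooth compactly supported data whose solutions blow up at one point with a non-constant profile, and then have any prescribed number of different continuations, all classical immediately after the blow-up time.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Fix $s\in(0,1)$, $n>2s$ and $p>1$. Our aim is to understand how singularities form, and what comes after them, for nonnegative solutions of
\begin{equation}\label{eq}
u_t+(-\Delta)^su=u^p,\qquad x\in\R^n.
\end{equation}
Set $\gamma=\frac{2s}{p-1}$. A self-similar function $u=|t|^{-\frac1{p-1}}W(x/|t|^{\frac1{2s}})$ solves \eqref{eq} when
\begin{equation}\label{profile}
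(-\Delta)^sW\pm\frac1{2s}\big(y\cdot\nabla W+\gamma W\big)=W^p,\qquad y\in\R^n.
\end{equation}
The upper sign corresponds to $t<0$ and gives \emph{backward profiles}, which describe blow-up. The lower sign corresponds to $t>0$ and gives \emph{forward profiles}, which describe the smoothing of a singular datum. Up to a multiple of the identity, the linear parts of \eqref{profile} are the fractional Ornstein--Uhlenbeck and L\'evy Fokker--Planck operators. Their radial spectral theory was developed by Chan, Fontelos and Gonz\'alez \cite{CFG}, who point to Hardy potentials and nonlinear problems as further directions.

For $s=1$ the picture is classical. Bounded backward profiles are constant up to the Sobolev exponent \cite{GK}. Between the Sobolev and the Joseph--Lundgren exponents there are infinitely many radial ones \cite{Troy,Lepin,BQ}, and solutions may be continued past the blow-up time, in more than one way \cite{GV,FM}. These constructions rest on the fact that the radial equation \eqref{profile} is an ODE.

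For $s<1$ there is no shooting method, and the linear part of \eqref{profile} is not symmetric in any weighted $L^2$ space. To our knowledge, no non-constant bounded backward profile was known for any $s<1$. We construct such profiles for all
\[
p>p_S:=\frac{n+2s}{n-2s}.
\]

We need some notation. For $-2s<\re z<n$,
\begin{equation}\label{Theta}
(-\Delta)^s|x|^{-z}=\Theta(z)|x|^{-z-2s},\qquad
\Theta(z)=2^{2s}\frac{\Gamma(\frac{z+2s}2)\Gamma(\frac{n-z}2)}{\Gamma(\frac z2)\Gamma(\frac{n-2s-z}2)}.
\end{equation}
Put $z_0=\frac{n-2s}2$ and $\sigma=z_0-\gamma$, so that $p>p_S$ means $\sigma>0$. The singular steady state is $u_*=L|x|^{-\gamma}$, where $L^{p-1}=\Theta(\gamma)$. Linearizing at $u_*$ produces the Hardy potential $\kappa|x|^{-2s}$ with $\kappa=p\,\Theta(\gamma)$. We say that $p$ is below the Joseph--Lundgren threshold if $\kappa$ exceeds the best Hardy constant (compare \cite{FW}):
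\begin{equation}\label{JL}
\kappa>\Theta(z_0).
\end{equation}
In this case there is a unique $\omega>0$ with $\Theta(z_0+i\omega)=\kappa$. We will see that \eqref{JL} holds whenever $0<\sigma\le2$. In particular it holds for all $p>p_S$ if $n\le4+2s$. Finally, $Q$ is the positive radial steady state with $Q(0)=1$ given by Proposition \ref{prop:Q}.

\begin{thm}\label{thm:back}
Let $s\in(0,1)$, $n>2s$, $p>p_S$, and assume \eqref{JL}. There is an infinite sequence of smooth, bounded, positive, radial backward profiles $W_j$. Moreover, for some $\mu_*,\delta,C>0$ and some $\mu_j\sim\mu_*e^{-\pi j/\omega}$,
\[
\sup_{y\neq0}|y|^\gamma\big|W_j(y)-\mu_j^{-\gamma}Q(y/\mu_j)\big|\le C\mu_j^\delta,
\]
and the limit $\ell_j=\lim_{|y|\to\infty}|y|^\gamma W_j(y)$ exists, with $|\ell_j-L|\le C\mu_j^\sigma$.
\end{thm}

Each $W_j$ gives a bounded solution of \eqref{eq} that blows up at a single point. It does so at the rate of the ODE $u'=u^p$, but not with its constant profile, and $\|W_j\|_\infty\to\infty$. By adding dummy variables we can remove \eqref{JL}, so a rigidity theorem of Giga--Kohn type fails for every supercritical exponent.

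\begin{cor}\label{cor:all}
For every $s\in(0,1)$, $n>2s$ and $p>p_S$ there are infinitely many smooth, bounded, positive, non-constant backward profiles.
\end{cor}

Our second theorem concerns \eqref{eq} with the datum $\ell|x|^{-\gamma}$. Let $\mathsf N(\ell)$ be the number of smooth, bounded, positive, radial forward profiles with $|y|^\gamma W(y)\to\ell$ as $|y|\to\infty$.

\begin{thm}\label{thm:forw}
Let $s\in(0,1)$, $n>2s$, $p>p_S$.
\begin{itemize}
\item[(i)] If \eqref{JL} holds, then $\mathsf N(L)=\infty$, and for $\ell$ close to $L$,
\[
\mathsf N(\ell)\ge\frac{\omega}{\pi\sigma}\log\frac1{|\ell-L|}-C.
\]
\item[(ii)] If \eqref{JL} fails, then $\mathsf N(\ell)=0$ for all $\ell\ge L$.
\end{itemize}
\end{thm}

The solution generated by $W_j$ tends to $\ell_j|x|^{-\gamma}$ at the blow-up time. It therefore has at least $j-C$ self-similar continuations. This behavior is not caused by the slow decay of $W_j$, as our last theorem shows. Write $P_t=e^{-t(-\Delta)^s}$, and call $u\ge0$ a \emph{mild solution} if
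\[
u(t)=P_tu(0)+\int_0^tP_{t-t'}\,u^p(t')\,dt'.
\]

\begin{thm}\label{thm:local}
Under the hypotheses of Theorem \ref{thm:back}, let $N\ge1$. For each large $j$ there are $0\le u_0\in C_c^\infty(\R^n)$ and $t_0>0$ with the following properties.
\begin{itemize}
\item[(i)] The solution of \eqref{eq} with datum $u_0$ blows up at $t=1$, only at $x=0$, and
\[
(1-t)^{\frac1{p-1}}u\big((1-t)^{\frac1{2s}}y,t\big)\to W_j(y)\quad\text{uniformly in }y,\text{ as }t\uparrow1.
\]
\item[(ii)] It has $N$ different extensions to a mild solution on $[0,1+t_0]$. Each one is classical for $t>1$ and bounded on $\R^n\times[1+\eps,1+t_0]$ for every $\eps>0$.
\end{itemize}
\end{thm}

We make no claim for $p\le p_S$. When \eqref{JL} fails, the profiles in Corollary \ref{cor:all} are cylindrical, and we do not know whether radial ones exist.

\medskip

We now describe the related literature. Blow-up for \eqref{eq} goes back to Sugitani \cite{Sug}. The closest result on \eqref{profile} that we know is due to Deng, Sire, Wei and Wu \cite{DSWW}, who prove rigidity of backward profiles and a monotonicity formula for $s=\frac12$, $n\le4$ and a range of subcritical exponents. The recent paper \cite{MT} notes that the classification of profiles is only partially understood. For the operator $(\partial_t-\Delta)^s$, which is different from ours, see \cite{SWWY,GOX}.

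Several ideas are borrowed. For local equations, matching a concentrated steady state with the linearization at a singular solution was used in \cite{BB,CRS}, and the case $s=1$ of Theorem \ref{thm:forw} is studied in \cite{SW}. Cutting off self-similar solutions by means of invariant manifolds is in the spirit of \cite{CRS,JS}. The treatment of a radial non-local equation as an infinite system of ODEs comes from \cite{Duke,ODE}. Supercritical steady states appear in \cite{ACGW}; we include a proof of their existence, since we need finer information. The use of Liouville's theorem for a periodic function of the Mellin variable follows \cite{CFG}. There, the periodic function is a quotient by an explicit solution. With a Hardy potential we have no such solution, and we use a quadratic expression instead.

\medskip

Section \ref{sec:mot} explains the strategy and is not used in the proofs. In Section \ref{sec:tools} we write \eqref{profile} as an integral equation. Section \ref{sec:Q} deals with the steady state, and Section \ref{sec:outer} with the linearization at $u_*$. Theorems \ref{thm:back} and \ref{thm:forw} and Corollary \ref{cor:all} are proved in Section \ref{sec:match}, and Theorem \ref{thm:local} in Section \ref{sec:local}. The Appendix contains a standard fact on semigroups.

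\medskip

We use the following conventions.
\begin{itemize}
\item We write $\alpha=2s$, $A=(-\Delta)^s$ and $\langle y\rangle=(1+|y|^2)^{1/2}$.
\item $G_t$ is the kernel of $P_t$, and $I=\int_0^\infty G_t\,dt=c|x|^{\alpha-n}$ is the Riesz kernel.
\item We always assume $p>p_S$. We also assume \eqref{JL}, except in the proofs of Corollary \ref{cor:all} and Theorem \ref{thm:forw}(ii).
\end{itemize}

\section{Motivation}\label{sec:mot}

\subsection{The local case $s=1$}
Put $W=|y|^{-\gamma}v(\ro)$ with $\ro=\log|y|$. Then \eqref{profile} becomes
\[
-v''-2\sigma v'+L^{p-1}v\pm\tfrac12e^{2\ro}v'=v^p.
\]
For $\ro\ll0$ the term with $e^{2\ro}$ is negligible and we have a damped oscillator. The steady state is an orbit $q$ that leaves $0$ and spirals into $L$:
\[
q(\ro)-L\approx\re\big(b\,e^{-(\sigma+i\omega)\ro}\big).
\]
Near $v=L$ the full equation linearizes to a Kummer equation. Up to a factor, just one of its solutions is admissible at $+\infty$, and this solution oscillates at $-\infty$ with a definite phase. A translate $q(\ro+T)$ can be matched with it when the two phases agree. This happens once in each interval of values of $T$ of length $\pi/\omega$.

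\subsection{The fractional setting}
ODE theory enters this argument three times. It gives $b\ne0$, it says that there is only one admissible outer solution, and it reduces the matching to two Cauchy data. For $s<1$ we replace the first step by a Wiener--Hopf index computation, the second by a periodic invariant in the Mellin variable, and the third by a uniform estimate for a single integral operator on the whole line.

\section{Mellin transform and Duhamel's formula}\label{sec:tools}

We keep the notation $W=|y|^{-\gamma}v(\ro)$, $\ro=\log|y|$, and set
\[
\widehat v(\zeta)=\int_\R e^{\zeta\ro}v(\ro)\,d\ro.
\]
This is the Mellin transform of $W$ at the point $\gamma+\zeta$.

\subsection{The symbol of the Riesz potential}
The operator $\cT v=|y|^{\gamma+\alpha}A(|y|^{-\gamma}v)$ commutes with translations in $\ro$. By \eqref{Theta}, it has the multiplier $\Theta(\gamma+\zeta)$ on the strip
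\[
\mathcal S=\{-\gamma-\alpha<\re\zeta<n-\gamma\}.
\]
Its inverse is the convolution $K_0f=|y|^\gamma I*(|y|^{-\gamma-\alpha}f)=k*f$. For $r<1$, the mean of $|e_1-r\theta|^{-2z_0}$ over $\theta\in\mathbb S^{n-1}$ is ${}_2F_1(z_0,1-s;\frac n2;r^2)$, a series with positive coefficients. Hence
\begin{equation}\label{k}
k(\ro)=e^{-\sigma\ro}\sum_{j\ge0}c_je^{-a_j|\ro|},\qquad a_j=z_0+2j,\quad c_j>0,
\end{equation}
and, for $|\re\zeta-\sigma|<z_0$,
\begin{equation}\label{khat}
\widehat k(\zeta)=\frac1{\Theta(\gamma+\zeta)}=\sum_{j\ge0}\frac{2a_jc_j}{a_j^2-(\zeta-\sigma)^2}.
\end{equation}
In particular $\sum c_j/a_j<\infty$, and $k(\ro)\le Ce^{\gamma\ro}$ for $\ro\le-1$. Like $I$, the kernel $k$ is locally in $L^r$ for some $r>1$. Stirling's formula gives $\Theta(z)\sim|\im z|^\alpha$ as $|\im z|\to\infty$ in vertical strips. We set
\[
D(\zeta)=\Theta(\gamma+\zeta)-\kappa.
\]
This function satisfies $D(2\sigma-\zeta)=D(\zeta)$, and it is real on $\R$ and on the line $\re\zeta=\sigma$.

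\begin{lemma}\label{lem:roots}
\begin{itemize}
\item[(i)] The zeros of $D$ in $|\re\zeta-\sigma|<z_0$ are $\sigma\pm i\omega$, and they are simple.
\item[(ii)] Let $0<|\beta-\sigma|<z_0$. Then $1-\kappa K_0$ is invertible on $e^{-\beta\ro}L^\infty$, and $(1-\kappa K_0)^{-1}K_0$ is convolution with a function in $L^1(e^{\beta\ro}d\ro)$. This function is one and the same $h_<$ for all $\beta<\sigma$, and one and the same $h_>$ for all $\beta>\sigma$. For some $c\in\C$,
\[
h_<-h_>=\re(cE),\qquad\text{where }E(\ro):=e^{-(\sigma+i\omega)\ro}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $w=(\zeta-\sigma)^2$. By \eqref{khat}, $\im\widehat k$ has the sign of $\im w$, so $\widehat k=1/\kappa$ forces $w\in(-\infty,z_0^2)$. On this interval $\widehat k$ increases from $0$ to $\infty$ with positive derivative. By \eqref{JL} it exceeds $1/\kappa$ at $w=0$. This proves (i).

For (ii) we must invert the transform
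\[
\frac{\widehat k}{1-\kappa\widehat k}=\frac1D=\sum_{i=1}^m\kappa^{i-1}\widehat k^{\,i}+\frac{\kappa^m\widehat k^{\,m}}D.
\]
The sum corresponds to iterated convolutions of $k$. For large $m$ the last term is integrable on the lines $\re\zeta=\beta$, so its inverse transform along such a line is $O(e^{-\beta\ro})$. Moving the line changes the result only by the residues at $\sigma\pm i\omega$. Since $\beta$ ranges over open intervals, the weighted integrability follows.
\end{proof}

\subsection{The integral equation}
Nothing in this subsection uses \eqref{JL}. The bound $G_t(x)\le Ct(t^{1/\alpha}+|x|)^{-n-\alpha}$ from \cite{BG} gives
\begin{equation}\label{Pt}
P_t|x|^{-a}\le C(t+|x|^\alpha)^{-a/\alpha},\qquad0<a<n.
\end{equation}
Define a positive density $\nu(\tau,\xi)$ on $(0,\infty)\times\R$ by
\[
\iint F(\tau,\xi)\,\nu\,d\tau\,d\xi=\int_0^\infty\!\!\int_{\R^n}F(\tau,\log|x|)\,G_\tau(e_1-x)\,|x|^{-\gamma-\alpha}\,dx\,d\tau.
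\]
Then $K_0f(\ro)=\iint f(\ro+\xi)\,\nu\,d\tau\,d\xi$, and \eqref{Pt} yields
\begin{equation}\label{nu}
\int_\R e^{-\zeta\xi}\nu(\tau,\xi)\,d\xi\le C(1+\tau)^{-1-\frac{\gamma+\zeta}\alpha},\qquad0\le\zeta\le\sigma.
\end{equation}
We introduce the positive operators
\begin{equation}\label{Kpm}
K_\pm f(\ro)=\iint_{\{1\pm e^{\alpha\ro}\tau>0\}}f\Big(\ro+\xi-\frac1\alpha\log(1\pm e^{\alpha\ro}\tau)\Big)\,\nu\,d\tau\,d\xi.
\end{equation}
They express Duhamel's formula for a self-similar source. Indeed, if
\[
F(x,t)=|x|^{-\gamma-\alpha}f\big(\log|x|-\tfrac1\alpha\log|t|\big),
\]
then by scaling
\[
\int_{-\infty}^{-1}P_{-1-t}F(t)\,dt=|x|^{-\gamma}K_+f(\log|x|),\qquad
\int_0^1P_{1-t}F(t)\,dt=|x|^{-\gamma}K_-f(\log|x|).
\]
Define also $g$ by $P_1|x|^{-\gamma}=|x|^{-\gamma}g(\log|x|)$. Then $0<g\le C\min(1,e^{\gamma\ro})$ and $g(+\infty)=1$.

Steady states, backward profiles, and forward profiles with datum $\ell|x|^{-\gamma}$ are thus obtained from
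\begin{equation}\label{int}
v=K_0v^p,\qquad v=K_+v^p,\qquad v=\ell g+K_-v^p,
\end{equation}
respectively. The constant $L$ solves all three, the last one with $\ell=L$. Moreover, in the sense of distributions,
\begin{equation}\label{diff}
\big(\cT\pm\tfrac1\alpha e^{\alpha\ro}\partial_\ro\big)K_\pm f=f,\qquad
\big(\cT-\tfrac1\alpha e^{\alpha\ro}\partial_\ro\big)g=0,
\end{equation}
whenever $|f|\le C(1+e^{-\sigma\ro})$.

\begin{lemma}\label{lem:K}
Let $K=K_\pm$ and $0\le\zeta\le\sigma$.
\begin{itemize}
\item[(a)] $K_+e^{-\zeta\ro}\le C(1+e^{-\zeta\ro})$ and $K_-e^{-\zeta\ro}\le Ce^{-\zeta\ro}\min(1,e^{-\alpha\ro})$.
\item[(b)] If $|f|+|f'|\le e^{-\zeta\ro}$ and $0<\delta\le\min(\alpha,\zeta)$, then $|(K-K_0)f|\le C(1+e^{-(\zeta-\delta)\ro})$.
\item[(c)] For $|f|\le1+e^{-\sigma\ro}$, the functions $K_0f$ are equicontinuous on $\R$. The functions $Kf$ have limits at $+\infty$ and are equicontinuous on $(-\infty,+\infty]$.
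\item[(d)] If $\ro_j\to-\infty$ and $|f_j(\ro_j+\xi)|\le1+e^{-\sigma\xi}$ for all $\xi$, then $(Kf_j-K_0f_j)(\ro_j+\cdot)\to0$ locally uniformly.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x=e^{\alpha\ro}\tau$. For $K_+$, part (a) follows from \eqref{nu} and $1+x\le(1+e^{\alpha\ro})(1+\tau)$. For $K_-$, the shift in \eqref{Kpm} is positive and $\tau<e^{-\alpha\ro}$.

In (b), the two integrands differ by at most $Cxe^{-\zeta(\ro+\xi)}$ if $x\le\frac12$, and by at most $Cx^{\zeta/\alpha}e^{-\zeta(\ro+\xi)}$ if $x>\frac12$. Both bounds are at most $C(x^{\delta/\alpha}+x^{\zeta/\alpha})e^{-\zeta(\ro+\xi)}$, and we integrate using \eqref{nu}.

For (c) and (d), write $Kf(\ro)=\int k_\ro(\xi)f(\ro+\xi)\,d\xi$, where
\[
k_\ro(\xi)=\int_{\{1\pm x>0\}}\nu\big(\tau,\xi+\tfrac1\alpha\log(1\pm x)\big)\,d\tau.
\]
Translations are continuous in $L^1((1+e^{-\sigma\xi})d\xi)$. For $\ro$ bounded above, the norm of the integrand in this space is at most $C(1+\tau)^{-1-\gamma/\alpha}$. By dominated convergence, $\ro\mapsto k_\ro$ is continuous on $[-\infty,+\infty)$, with $k_{-\infty}(\xi)=k(-\xi)$. This gives (d), and (c) at finite points. Near $+\infty$ we apply the same argument to
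\[
K_+f(\ro)=\iint f\big(\xi-\tfrac1\alpha\log(e^{-\alpha\ro}+\tau)\big)\,\nu\,d\tau\,d\xi,
\]
while $K_-f=O(e^{-\alpha\ro})$ by (a).
\end{proof}

The next lemma gives regularity at the origin.

\begin{lemma}\label{lem:origin}
Let $K$ be $K_0$ or $K_\pm$. Suppose that $\phi$ and $U\ge0$ are bounded, $U(-\infty)=0$, and
\[
|\phi|\le K(U|\phi|)+Ce^{\gamma\ro}.
\]
Then $\phi=O(e^{\beta\ro})$ for all $0<\beta<\gamma$. If $U=O(e^{a\ro})$ for some $a>0$, then $\phi=O(e^{\gamma\ro})$.
\end{lemma}

\begin{proof}
Let $m_\beta=\min(1,e^{\beta\ro})$ for $\beta\ge0$. In \eqref{Kpm} the shift is at most $1/\alpha$ if $e^{\alpha\ro}\tau\le\frac12$, and the remaining region has mass $O(e^{\gamma\ro})$ by \eqref{nu}. Together with the decay of $k$, this gives
\[
Km_\beta\le Cm_{\min(\beta,\gamma)}\qquad\text{for }\beta\ne\gamma.
\]
Let $0<\beta<\gamma$ and $M_\eps=\sup|\phi|/(\eps+m_\beta)$. For any $\theta>0$ we have $U|\phi|\le\theta M_\eps(\eps+m_\beta)+C_\theta m_\beta$. Hence $M_\eps\le C\theta M_\eps+C_\theta'$. Taking $\theta$ small and letting $\eps\to0$ proves the first claim. For the second, choose $\beta<\gamma<\beta+a$ and use $U|\phi|\le Cm_{\beta+a}$.
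\end{proof}

Suppose now that $v$ is a bounded positive solution of one of the equations \eqref{int}, with $v(-\infty)=0$. Applying the lemma twice with $U=v^{p-1}$ shows that $W=|y|^{-\gamma}v$ is bounded. Bounded positive mild solutions are classical, and they are smooth in $x$ by the usual interior estimates. So $W$ is a smooth profile.

\section{The steady state}\label{sec:Q}

\begin{prop}\label{prop:Q}
There is a smooth, positive, radially nonincreasing solution of $AQ=Q^p$ with $Q(0)=1$ and the following properties. Write $Q=|x|^{-\gamma}q(\log|x|)$ and $V=pq^{p-1}$.
\begin{itemize}
\item[(i)] $q=K_0q^p$, $q(+\infty)=L$, and $|q'|\le C\min(e^{\gamma\ro},e^{-\sigma\ro})$.
\item[(ii)] Every bounded solution of $\phi=K_0(V\phi)$ is a multiple of $q'$.
\item[(iii)] $q-L=\re(bE)+O(e^{-3\sigma\ro/2})$ as $\ro\to+\infty$, with $b\ne0$.
\end{itemize}
\end{prop}

We will use two published results.
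\begin{itemize}
\item Frank, Lenzmann and Silvestre \cite[Theorem 1]{FLS}: let $U$ be radial, nondecreasing in $|x|$, and of class $C^{0,a}(\R^n)$ with $a>\max(0,1-2s)$. If $h$ is a bounded radial solution of $Ah+Uh=0$ that vanishes at the origin and at infinity, then $h\equiv0$.
\item Krein \cite{Krein}: let $k_1\in L^1(\R)$, and assume that the symbol of $f\mapsto f-k_1*f$ has no real zeros. Then the compression of this operator to $L^2(\R_+)$ is Fredholm. Up to a fixed sign, its index is the winding number of the symbol.
\end{itemize}

\begin{proof}
\emph{Step 1. Approximation.} Let $\eps>0$. Consider the map that sends $u$ to $I*((u^p+\eps)1_{B_1})$, divided by its value at the origin. It is continuous and compact, and it preserves the convex set of radially nonincreasing $u\in C(\overline B_1)$ with $0\le u\le1$. By Schauder's theorem it has a fixed point. After a dilation we obtain
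\[
Q_\eps=I*\big((Q_\eps^p+\eps)1_{B_{R_\eps}}\big),\qquad Q_\eps(0)=1,\qquad R_\eps\ge c>0.
\]
Monotonicity gives $Q_\eps(r)\ge cr^\alpha(Q_\eps(r)^p+\eps)$ for $r\le R_\eps$. Therefore $Q_\eps(r)\le Cr^{-\gamma}$ for such $r$, and $\eps R_\eps^\alpha\le CR_\eps^{-\gamma}$. In particular $\eps R_\eps^\alpha\to0$. The $Q_\eps$ are uniformly H\"older continuous \cite{Sil}. Along a subsequence, dominated convergence gives a limit with
\[
Q=I*(Q^p1_{B_R}),\qquad Q(0)=1,\qquad0<R\le\infty.
\]
The function $q$ is bounded, and $q(\pm\infty)=0$ if $R<\infty$.

\emph{Step 2. A Hamiltonian.} Let $f=q^p1_{\{\ro<\log R\}}$. By \eqref{k}, $q=\sum c_jy_j$ with $y_j=e^{-\sigma\ro-a_j|\ro|}*f$. These functions satisfy
\[
y_j''+2\sigma y_j'-(a_j^2-\sigma^2)y_j=-2a_jf,\qquad a_j|y_j|+|y_j'|\le C.
\]
Since $\sum c_j/a_j<\infty$, the function
\[
H=\sum_j\frac{c_j}{4a_j}\Big(y_j'^2-(a_j^2-\sigma^2)y_j^2\Big)+\frac{q^{p+1}}{p+1}1_{\{\ro<\log R\}}
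\]
is bounded. The derivative of the $j$th summand is $-\sigma\frac{c_j}{a_j}y_j'^2-c_jy_j'f$. The series for $q$ converges uniformly, and $f$ has locally bounded variation because $Q$ is monotone. Integration by parts then gives $\sum_j\int c_jy_j'f\,d\ro=\int f\,dq$ on bounded intervals. The jump of $H$ at $\log R$ is downwards, so
\[
H(\ro_1)-H(\ro_2)\ge\frac{\sigma c_0}{a_0}\int_{\ro_1}^{\ro_2}y_0'^2\,d\ro,\qquad\ro_1<\ro_2.
\]
We have $H(-\infty)=0$. If $q(+\infty)=0$, then also $H(+\infty)=0$, and so $y_0\equiv0$, which is false. Hence $R=\infty$, and $q$ does not tend to $0$ at $+\infty$.

Next, $y_0'\in L^2$ and $q$ is uniformly continuous. For any limit of translates $q(\cdot+\ro_i)$ with $\ro_i\to+\infty$, the corresponding $y_0$ is constant. By the ODE for $y_0$, the limit itself is constant, and hence equal to $0$ or $L$. By connectedness, $q(+\infty)=L$.

Interior estimates \cite{Sil} show that $Q$ is smooth. Applied to $\lambda^\gamma Q(\lambda x)$ on a fixed annulus, they give $|q'|\le C\min(1,e^{\gamma\ro})$. Differentiating the equation, we get $q'=K_0(Vq')$.

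\emph{Step 3. The kernel.} We have $V=O(e^{\alpha\ro})$. If $\phi=K_0(V\phi)$ is bounded, Lemma \ref{lem:origin} shows that $h=|x|^{-\gamma}\phi$ is bounded. This function is continuous, tends to zero at infinity, and solves $Ah=pQ^{p-1}h$. The potential $-pQ^{p-1}$ is nondecreasing and Lipschitz, so by \cite{FLS} $h$ is determined by $h(0)$. For $\phi=q'$ we have $h(0)=\gamma\ne0$. This proves (ii).

\emph{Step 4. The expansion.} Let $U=V-\kappa$, which tends to $0$ at $+\infty$. By Lemma \ref{lem:roots}, $q'=h_<*(Uq')$. Fix $\beta=\frac34\sigma$. For large $\ro_0$, the map $\phi\mapsto h_<*(U\phi1_{\{\ro>\ro_0\}})$ is a contraction both on $L^\infty$ and on $L^\infty\cap e^{-\beta\ro}L^\infty$. The remaining term $h_<*(Uq'1_{\{\ro\le\ro_0\}})$ belongs to both spaces. Hence $q'=O(e^{-\beta\ro})$.

It follows that $|Uq'|\le C\min(1,e^{-3\sigma\ro/2})$, and so
\[
q'=\re(cE)*(Uq')+h_>*(Uq')=\re(b_1E)+O(e^{-3\sigma\ro/2}).
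\]
This completes (i). Integration gives (iii), except for the claim $b\ne0$.

\emph{Step 5. The amplitude is not zero.} For $\beta=\sigma\pm\frac\sigma4$, consider $T_\beta\phi=\phi-K_0(V\phi)$ on $L^2(e^{2\beta\ro}d\ro)$. The function $V-\kappa1_{\{\ro>0\}}$ vanishes at $\pm\infty$, so $T_\beta$ is a compact perturbation of $\phi\mapsto\phi-\kappa K_0(\phi1_{\{\ro>0\}})$. This operator is block triangular. Its diagonal blocks are the identity and a Wiener--Hopf operator with symbol $1-\kappa\widehat k(\beta+i\,\cdot)$. By Krein's theorem, the argument principle and Lemma \ref{lem:roots}(i), the two operators $T_\beta$ are Fredholm, and their indices differ by $2$.

By \eqref{k}, $K_0$ is symmetric for the pairing $\int\phi\psi\,e^{2\sigma\ro}d\ro$. The cokernel of $T_\beta$ therefore consists of the solutions of $\psi=VK_0\psi$ in $L^2(e^{2(2\sigma-\beta)\ro}d\ro)$. The map $\psi\mapsto K_0\psi$ identifies it with $\ker T_{2\sigma-\beta}$. If the two kernels had the same dimension, both indices would vanish. So their dimensions differ.

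Let $\phi\in\ker T_\beta$. Since $e^{\beta\ro}k\in L^1\cap L^r$ for some $r>1$, iterating the equation gives $\phi=O(e^{-\beta\ro})$. Since $V\le C\min(1,e^{\alpha\ro})$, each further iteration replaces $\beta$ by $\max(\beta-\alpha,0)$. Thus $\phi$ is bounded, and by (ii) it is a multiple of $q'$. If $b=0$, then $q'$ belongs to both spaces, and both kernels equal $\R q'$. This is a contradiction.
\end{proof}

\section{The linearized problem via Mellin transform}\label{sec:outer}

From now on we fix $0<\delta<\min(\alpha,\sigma)$ and put $w_\infty(\ro)=1+e^{-(\sigma-\delta)\ro}$. The linearization of \eqref{profile} at $u_*$ has two oscillating modes at the origin, $E$ and $\overline E$. We show that an admissible solution cannot contain only one of them.

\begin{prop}\label{prop:outer}
Let $\phi:\R\to\C$ be continuous, with $\phi=bE+O(w_\infty)$ for some $b\in\C$. Assume one of the following:
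\begin{itemize}
\item[$(+)$] $\phi=\kappa K_+\phi$;
\item[$(-)$] $\phi=\kappa K_-\phi+cg$, where $c\in\C$ and $bc=0$.
\end{itemize}
Then $\phi\equiv0$.
\end{prop}

\begin{proof}
\emph{Step 1. A difference equation.} By \eqref{diff}, $\phi$ is annihilated by $\mathcal A=\cT-\kappa\pm\frac1\alpha e^{\alpha\ro}\partial_\ro$. In general there is no strip where $\widehat\phi$ converges, so we split $\phi$ into $\phi_1=\phi1_{\{\ro<0\}}$ and $\phi_2=\phi1_{\{\ro>0\}}$. The transform $\widehat\phi_2$ is holomorphic for $\re\zeta<0$, and $\widehat\phi_1-b/(\zeta-\sigma-i\omega)$ is holomorphic for $\re\zeta>\sigma-\delta$. Both functions are bounded in smaller half-planes.

Consider the distribution $F=\mathcal A\phi_1=-\mathcal A\phi_2$. The integral formula for $A$ gives
\[
F=\cT\phi_1=O(e^{-(n-\gamma)\ro})\quad(\ro>1),\qquad
F=-\cT\phi_2=O(e^{(\gamma+\alpha)\ro})\quad(\ro<-1).
\]
So $\widehat F$ is holomorphic in $\mathcal S$, with polynomial growth in closed substrips. Taking transforms,
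\begin{align}
D(\zeta)\widehat\phi_1(\zeta)\mp\tfrac{\zeta+\alpha}\alpha\,\widehat\phi_1(\zeta+\alpha)&=\widehat F(\zeta),&&\sigma<\re\zeta<n-\gamma,\label{rec1}\\
D(\zeta)\widehat\phi_2(\zeta)\mp\tfrac{\zeta+\alpha}\alpha\,\widehat\phi_2(\zeta+\alpha)&=-\widehat F(\zeta),&&-\gamma-\alpha<\re\zeta<-\alpha.\label{rec2}
\end{align}
Identity \eqref{rec1} extends to $\re\zeta>\sigma-\delta$. Identity \eqref{rec2} continues $\widehat\phi_2$ meromorphically to $\re\zeta<n-\gamma+\alpha$, with polynomial growth in vertical strips. The poles are at most simple and lie at the points $j\alpha$, $j\ge0$. Their residues satisfy
\[
r_{j+1}=\pm\frac{D(j\alpha)}{j+1}\,r_j.
\]
Let $J\alpha$ be the multiple of $\alpha$ that lies in $(\sigma,\sigma+\alpha]$. Since $D$ has no zeros in $[0,\sigma]$,
\begin{equation}\label{res}
r_0,\dots,r_J\ \text{ are either all zero or all nonzero.}
\end{equation}
In case $(-)$ with $c=0$, Lemma \ref{lem:K}(a) gives $\phi=O(e^{-\alpha\ro})$ at $+\infty$, so they are all zero.

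On the strip $\Sigma=\{\sigma-\delta<\re\zeta<\sigma+\alpha+\delta\}$ define
\[
m(\zeta)=\frac{\widehat\phi_1(\zeta)+\widehat\phi_2(\zeta)}{\Gamma(-\zeta/\alpha)}.
\]
The Gamma function removes the real poles. So $m$ is holomorphic, except for a simple pole at $\sigma+i\omega$ when $b\ne0$. By Stirling's formula, $|m|\le C|\zeta|^Ce^{\frac\pi{2\alpha}|\im\zeta|}$ for large $|\im\zeta|$ in closed substrips. Adding \eqref{rec1} and \eqref{rec2} we obtain
\begin{equation}\label{rec}
m(\zeta+\alpha)=\mp D(\zeta)\,m(\zeta),\qquad|\re\zeta-\sigma|<\delta.
\end{equation}

\emph{Step 2. A periodic invariant.} Write $\zeta^*=2\sigma-\overline\zeta$, so that $\overline{D(\zeta^*)}=D(\zeta)$. The function
\[
B(\zeta)=m(\zeta)\,\overline{m(\zeta^*+\alpha)}
\]
is meromorphic in $\Sigma$. For $|\re\zeta-\sigma|<\delta$, \eqref{rec} gives
\begin{equation}\label{B}
B(\zeta)=\mp D(\zeta)\,m(\zeta)\,\overline{m(\zeta^*)}=B(\zeta+\alpha).
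\end{equation}
Hence $B$ is a meromorphic function of $w=e^{2\pi i\zeta/\alpha}\in\C\setminus\{0\}$. Up to logarithms it grows at most like $|w|^{-1/2}$ at $0$ and like $|w|^{1/2}$ at $\infty$, so both singularities are removable.

On the line $\re\zeta=\sigma$ we have $\zeta^*=\zeta$, and $D$ vanishes at $\sigma\pm i\omega$. By \eqref{B}, $B$ vanishes at $\sigma-i\omega$ and has at most a simple pole at $\sigma+i\omega$. There are no other poles modulo $\alpha$. Thus $B$ is a rational function of $w$ of degree at most one. We claim that $B\equiv0$.
\begin{itemize}
\item If $b=0$, then $B$ has no pole. It is constant and has a zero.
\item In case $(+)$, we have $B=|m|^2\ge0$ on the line $\re\zeta=\sigma+\frac\alpha2$. On the line $\re\zeta=\sigma$ we have $B=-D|m|^2$, which is nonpositive for large $|\im\zeta|$. So $B$ has a second zero at $w=0$.
\item In case $(-)$ with $c=0$, we have $r_J=0$, so $m(J\alpha)=0$. Hence $B$ has a second zero on $|w|=1$.
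\end{itemize}
This proves the claim. Since $B=|m|^2$ on a line, $m\equiv0$.

\emph{Step 3. Conclusion.} Now $\widehat\phi_1=-\widehat\phi_2$ in $\Sigma$. The function $\widehat\phi_1$ has no real pole and $\widehat\phi_2$ has only real poles. So $b=0$ and $r_J=0$, and by \eqref{res} all of $r_0,\dots,r_J$ vanish. Therefore $\widehat\phi_1$ and $-\widehat\phi_2$ combine to an entire function of polynomial growth, which tends to $0$ along the positive real axis. It must be zero, and $\phi\equiv0$.
\end{proof}

Let $X_\infty$ be the space of real continuous functions that are $O(w_\infty)$ on $\R$.

\begin{cor}\label{cor:outer}
Let $K=K_\pm$. There is $\eta\in X_\infty$ with a finite limit at $+\infty$, and with $\eta=g$ if $K=K_-$, such that:
\begin{itemize}
\item[(i)] if $\phi\in X_\infty$, $c\in\R$ and $(1-\kappa K)\phi=c\eta$, then $\phi=0$ and $c=0$;
\item[(ii)] for some $b_0\in\C$, the function $(1-\kappa K)\re(b_0E)$ is not in $(1-\kappa K)X_\infty$.
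\end{itemize}
\end{cor}

\begin{proof}
Since $\kappa K_0E=E$, we have $(1-\kappa K)E=\kappa(K_0-K)E$. By Lemma \ref{lem:K}(b),(c), the real and imaginary parts of this function are in $X_\infty$ and have limits at $+\infty$. If both were in $(1-\kappa K)X_\infty$, we would contradict Proposition \ref{prop:outer} with $b=1$ and $c=0$. This proves (ii).

For $K_+$ we take $\eta=(1-\kappa K)\re(b_0E)$. Then in (i) we must have $c=0$, and Proposition \ref{prop:outer} gives $\phi=0$. For $K_-$, (i) is Proposition \ref{prop:outer} with $b=0$.
\end{proof}

\section{Construction of the profiles}\label{sec:match}

We treat $K=K_+$ and $K=K_-$ together. For large $T$ put
\[
q_T=q(\cdot+T),\qquad V_T=V(\cdot+T),\qquad w_T(\ro)=1+e^{-(\sigma-\delta)\max(\ro,-T)}.
\]
Let $X$ be the space of real continuous functions on $[-\infty,+\infty]$ that vanish at $-\infty$. We give it the equivalent norms $\|\phi\|_T=\sup|\phi|/w_T$. By Lemma \ref{lem:K}, $K$ maps $X$ to itself and $Kw_T\le Cw_T$. Here and below, constants do not depend on $T$.

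For $K_-$ let $\eta_T=g$. For $K_+$ let $\eta_T=\chi(\cdot+T)\eta$, where $\chi$ is continuous, $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. In both cases $\eta_T\in X$ and $\|\eta_T\|_T\le C$.

\subsection{The linear estimate}
Define $\mathcal L_T:X\times\R\to X\times\R$ by
\[
\mathcal L_T(\phi,c)=\Big(\phi-K(V_T\phi)-c\eta_T,\ \ e^{-(\sigma-\delta)T}\int_\R\phi\,q_T'\,d\ro\Big).
\]

\begin{lemma}\label{lem:inv}
For large $T$ the operator $\mathcal L_T$ is invertible. Its inverse is bounded uniformly in $T$ for the norm $\|\phi\|_T+|c|$.
\end{lemma}

\begin{proof}
The map $\phi\mapsto K(V_T\phi)$ is compact on $X$, by Lemma \ref{lem:K}(c) and because $KV_T$ vanishes at $-\infty$. So $\mathcal L_T$ is Fredholm of index zero, and an a priori estimate suffices. If it fails, there are $T_j\to\infty$ and $(\phi_j,c_j)$ with $\|\phi_j\|_{T_j}+|c_j|=1$ such that $\mathcal L_{T_j}(\phi_j,c_j)\to0$ in the same norms. We pass to subsequences freely.

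By Lemma \ref{lem:K}(c), $\phi_j$ converges to some $\phi\in X_\infty$, uniformly on each half-line $[\ro_0,+\infty]$. Also $c_j\to c$. Dominated convergence gives $(1-\kappa K)\phi=c\eta$, so $\phi=0$ and $c=0$ by Corollary \ref{cor:outer}. Hence there are points $\ro_j\to-\infty$ with $|\phi_j(\ro_j)|\ge\frac12w_{T_j}(\ro_j)$.

The functions $\psi_j(\xi)=\phi_j(\ro_j+\xi)/w_{T_j}(\ro_j)$ are bounded by $1+e^{-(\sigma-\delta)\xi}$. By Lemma \ref{lem:K}(c),(d), they converge locally uniformly to some $\psi$, and $|\psi(0)|\ge\frac12$. There are three cases.
\begin{itemize}
\item If $\ro_j+T_j\to+\infty$, then $\psi=\kappa K_0\psi$ and $|\psi|\le e^{-(\sigma-\delta)\xi}$. Lemma \ref{lem:roots}(ii) gives $\psi=0$.
\item If $\ro_j+T_j\to d\in\R$, then the $\psi_j$ are uniformly bounded. The limit satisfies $\psi=K_0(V(\cdot+d)\psi)$ and $\int\psi\,q'(\cdot+d)=0$. Proposition \ref{prop:Q}(ii) gives $\psi=0$.
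\item If $\ro_j+T_j\to-\infty$, then $V_{T_j}(\ro_j+\cdot)\to0$ pointwise, so $\psi=0$.
\end{itemize}
Each case contradicts $|\psi(0)|\ge\frac12$.
\end{proof}

\subsection{The nonlinear problem}

\begin{prop}\label{prop:match}
For large $T$ there are $\phi_T\in X$ and $c(T)\in\R$, continuous in $T$, such that $\|\phi_T\|_T\le C$ and $v_T=q_T+e^{-\sigma T}\phi_T$ solves
\begin{equation}\label{proj}
v_T-L=K\big(|v_T|^p-L^p\big)+e^{-\sigma T}c(T)\,\eta_T.
\end{equation}
Moreover, for some $c_*>0$ and $\vartheta\in\R$,
\begin{equation}\label{cT}
c(T)=c_*\cos(\omega T+\vartheta)+o(1)\qquad\text{as }T\to\infty.
\end{equation}
\end{prop}

\begin{proof}
Let $\eps=e^{-\sigma T}$ and $f_T=q_T^p-L^p$, so that $q_T-L=K_0f_T$. Then \eqref{proj} reads
\begin{equation}\label{fix}
\phi-K(V_T\phi)-c\eta_T=\mathcal E_T+K\cN_T(\phi),
\end{equation}
where
\[
\mathcal E_T=\eps^{-1}(K-K_0)f_T,\qquad\cN_T(\phi)=\eps^{-1}\big(|q_T+\eps\phi|^p-q_T^p-\eps V_T\phi\big).
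\]
Proposition \ref{prop:Q} gives $|f_T|+|f_T'|\le Ce^{-\zeta(\ro+T)}$ for $0\le\zeta\le\sigma$. We apply Lemma \ref{lem:K}(b) twice. With $\zeta=\sigma$ it gives $|\mathcal E_T|\le Cw_\infty$, and with $\zeta=\delta$ it gives $|\mathcal E_T|\le Ce^{(\sigma-\delta)T}$. Hence $\|\mathcal E_T\|_T\le C$. By Lemma \ref{lem:K}(c),(d), $\mathcal E_T\in X$.

Next, $\eps\|\phi\|_\infty\le2e^{-\delta T}\|\phi\|_T$. So on any fixed ball of $(X,\|\cdot\|_T)$, the map $K\cN_T$ has Lipschitz constant $O(e^{-\delta T\min(1,p-1)})$, and it vanishes at $0$. By Lemma \ref{lem:inv} and the contraction principle, \eqref{fix} has a unique solution in a fixed large ball with $\int\phi\,q_T'=0$. The operators and the data depend continuously on $T$ in norm, and so does the solution.

It remains to prove \eqref{cT}. Let $T_i\to\infty$ be such that $be^{-i\omega T_i}\to b'$, with $b$ as in Proposition \ref{prop:Q}. Then $e^{\sigma T_i}f_{T_i}\to\kappa\re(b'E)$ pointwise, and these functions are bounded by $Ce^{-\sigma\ro}$. Therefore
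\[
\mathcal E_{T_i}\to\kappa(K-K_0)\re(b'E)=-(1-\kappa K)\re(b'E).
\]
By Lemma \ref{lem:K}(c), a subsequence of $(\phi_{T_i},c(T_i))$ converges locally to a pair $(\phi,c)\in X_\infty\times\R$ with
\begin{equation}\label{lim}
(1-\kappa K)\big(\phi+\re(b'E)\big)=c\eta.
\end{equation}
Every $b'$ with $|b'|=|b|$ arises in this way, and $b\ne0$. By linearity, \eqref{lim} is solvable for every $b'\in\C$. By Corollary \ref{cor:outer}(i) the solution is unique, so $c=\mathcal C(b')$ for an $\R$-linear map $\mathcal C:\C\to\R$. By Corollary \ref{cor:outer}(ii), $\mathcal C(b_0)\ne0$. We conclude that $c(T)=\mathcal C(be^{-i\omega T})+o(1)$ with $\mathcal C\ne0$, which is \eqref{cT}.
\end{proof}

For later use we note that
\begin{equation}\label{close}
\|v_T-q_T\|_\infty\le Ce^{-\delta T},\qquad|v_T(+\infty)-L|\le Ce^{-\sigma T}.
\end{equation}
Since $q(-\infty)=0$ and $q(+\infty)=L$, we have $\inf_{h\ge d}\|q(\cdot+h)-q\|_\infty>0$ for each $d>0$. Thus $v_T\ne v_{T'}$ when $|T-T'|\ge d$ and $T,T'$ are large.

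\subsection{Proofs of the existence theorems}

\begin{proof}[Proof of Theorem \ref{thm:back}]
Take $K=K_+$. By \eqref{cT} and the intermediate value theorem, $c$ has zeros $T_j$ with $\omega T_j+\vartheta=\frac\pi2+j\pi+o(1)$. Since $K_+L^p=L$, equation \eqref{proj} becomes $v=K_+|v|^p$ for $v=v_{T_j}$. Hence $v>0$. By the discussion after Lemma \ref{lem:origin}, $W_j=|y|^{-\gamma}v$ is a smooth bounded backward profile. The estimates follow from \eqref{close} with $\mu_j=e^{-T_j}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
The function $R(x)=\Gamma(x+s)/\Gamma(x)$ is increasing for $x>0$, and $pR(\frac\gamma2)=R(\frac\gamma2+1)$. By \eqref{Theta},
\[
\kappa=4^sR\Big(\frac{z_0+2-\sigma}2\Big)R\Big(\frac{z_0+\sigma}2\Big),\qquad\Theta(z_0)=4^sR\Big(\frac{z_0}2\Big)^2.
\]
So \eqref{JL} holds when $0<\sigma\le2$. Now let $n'\le n$ be the least positive integer with $\frac{n'-2s}2>\gamma$. In dimension $n'$ we have $0<\sigma\le\frac12$, so Theorem \ref{thm:back} applies. Profiles on $\R^{n'}$ are also profiles on $\R^n$, independent of the last $n-n'$ variables.
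\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forw}]
(i) Take $K=K_-$. Since $L=Lg+K_-L^p$, equation \eqref{proj} becomes
\[
v_T=\ell(T)g+K_-|v_T|^p,\qquad\ell(T)=L+e^{-\sigma T}c(T).
\]
For large $T$ we have $\ell(T)>0$. So $v_T$ is positive and gives a smooth bounded forward profile, with $v_T(+\infty)=\ell(T)$.

Let $I_j$ be the interval where $j\pi+\frac\pi3\le\omega T+\vartheta\le j\pi+\frac{2\pi}3$. For $j\ge j_0$, the values of $c$ at the endpoints of $I_j$ have opposite signs and modulus at least $c_*/4$. Hence $\ell(T)=\ell$ has a solution in $I_j$ whenever $|\ell-L|<\frac{c_*}4e^{-\sigma\max I_j}$. The intervals are uniformly separated, so for large $j_0$ they give different profiles. Counting the admissible $j$ proves (i).

(ii) Suppose that there is such a profile. By Duhamel's formula it satisfies $v=\ell g+K_-v^p$, and $v(-\infty)=0$. Let $\phi=(L-v)_+$. Since $\ell\ge L$ and $L^p-v^p\le\kappa(L-v)$, we have $\phi\le\kappa K_-\phi$.

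Starting from $\phi\le L$, repeated use of Lemma \ref{lem:K}(a) shows that $e^{\sigma\ro}\phi\to0$ at $+\infty$. The same holds at $-\infty$. So $e^{\sigma\ro}\phi$ attains a maximum $M$, and $M>0$ because $\phi(-\infty)=L$. But $K_-e^{-\sigma\ro}<K_0e^{-\sigma\ro}=e^{-\sigma\ro}/\Theta(z_0)$. At the maximum point this gives $M<\kappa M/\Theta(z_0)\le M$, a contradiction.
\end{proof}

\section{Compactly supported data}\label{sec:local}

Here we prove Theorem \ref{thm:local}. We write the nonlinearity as $|u|^p$; mild solutions with nonnegative data are then nonnegative. By Theorems \ref{thm:back} and \ref{thm:forw}, we can fix $W=W_j$ and $\ell=\ell_j$ with $\mathsf N(\ell)\ge N$.

For $0\le d<n$ let $\cB_d=\{f:\langle y\rangle^df\in C_0(\R^n)\}$, with the weighted supremum norm. In backward and forward self-similar variables, the linear equation gives the semigroups
\begin{equation}\label{S0}
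S_+(\tau)f=e^{-\frac{\gamma\tau}\alpha}(P_{1-e^{-\tau}}f)(e^{-\frac\tau\alpha}y),\qquad
S_-(\tau)f=e^{\frac{\gamma\tau}\alpha}(P_{e^\tau-1}f)(e^{\frac\tau\alpha}y).
\end{equation}
Clearly $\|S_+(\tau)\|\le e^{-\gamma\tau/\alpha}$ on $\cB_0$. By \eqref{Pt}, $\|S_-(\tau)\|\le Ce^{(\gamma-d)\tau/\alpha}$ on $\cB_d$. Our profiles are $O(\langle y\rangle^{-\gamma})$, so Lemma \ref{lem:dich} applies to the linearization at each of them.

\subsection{Blow-up}
Write $u=(1-t)^{-\gamma/\alpha}(W+h)(y,\tau)$, with $y=x(1-t)^{-1/\alpha}$ and $\tau=-\log(1-t)$. Let $S$ be the perturbation of $S_+$ by the potential $pW^{p-1}$ on $\cB_0$. Then $h$ evolves by $S$, with the source
\[
\cN(h)=|W+h|^p-W^p-pW^{p-1}h.
\]
The Lipschitz constant of $\cN$ on a ball of $\cB_0$ about $0$ tends to zero with the radius. Choose $\beta$ with $0<p\beta<\min(1,\gamma/\alpha)$, in such a way that Lemma \ref{lem:dich} applies with $\lambda=-a$, where $a=\gamma/\alpha-\beta>0$. Let $\Pi$ be the corresponding projection. For small $h_0\in\ker\Pi$, the equation
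\[
h(\tau)=S(\tau)h_0+\int_0^\tau S(\tau-\theta)(1-\Pi)\cN(h(\theta))\,d\theta-\int_\tau^\infty S(\tau-\theta)\Pi\cN(h(\theta))\,d\theta
\]
is solved by contraction in the norm $\sup_{\tau\ge0}e^{a\tau}\|h(\tau)\|_\infty$. The initial values of these solutions form a graph $\Pi h(0)=\Phi((1-\Pi)h(0))$. Here $\Phi(0)=0$, and the Lipschitz constant of $\Phi$ is as small as we wish near $0$.

By density, there are $\psi_1,\dots,\psi_m\in C_c^\infty$ such that the $\Pi\psi_i$ form a basis of the range of $\Pi$. Let $\chi_R$ be a smooth cutoff with $0\le\chi_R\le1$ and $\chi_R=1$ on $B_R$, and put
\[
u_0=\chi_RW+\sum_ix_i\psi_i.
\]
We have $\|(1-\chi_R)W\|_\infty\to0$ as $R\to\infty$. So for large $R$, the condition that $u_0-W$ lie on the graph is a contraction for $(x_i)\in\R^m$, and its solution tends to $0$ as $R\to\infty$. Since $W>0$, we get $0\le u_0\in C_c^\infty$ for large $R$.

Let $u_W$ be the self-similar solution with profile $W$ and blow-up time $1$, and put $z=u-u_W$. We have shown that
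\begin{equation}\label{z}
\|z(t)\|_\infty\le C(1-t)^{-\beta}.
\end{equation}
This gives the convergence in (i).

\subsection{The solution at the blow-up time}
From $u_W\le C|x|^{-\gamma}$ and \eqref{z} we get
\[
|u^p-u_W^p|\le C|x|^{-\alpha}(1-t)^{-\beta}+C(1-t)^{-(p-1)\beta}|z|.
\]
The coefficient of $|z|$ is independent of $x$ and integrable in time. Also $|z(0)|\le C\langle x\rangle^{-\gamma}\le C|x|^{-\alpha\beta}$. Iterating Duhamel's formula and using \eqref{Pt}, we find for $t<1$
\[
|z(x,t)|\le CP_t|x|^{-\alpha\beta}+C\int_0^t\frac{(1-t')^{-\beta}}{t-t'+|x|^\alpha}\,dt'\le C|x|^{-\alpha\beta}.
\]
So the origin is the only blow-up point, and (i) is proved. By dominated convergence, Duhamel's formula holds up to $t=1$ for $x\ne0$, and
\begin{equation}\label{trace}
u(x,1)=\ell|x|^{-\gamma}+z_1(x),\qquad|z_1|\le C|x|^{-\alpha\beta}.
\end{equation}

\subsection{Continuation}
We shift the blow-up time to $t=0$. Let $\widetilde W$ be one of the $N$ forward profiles with limit $\ell$, and let $\widetilde u$ be the corresponding self-similar solution. With $y=xt^{-1/\alpha}$ and $\tau=\log t$, we look for a solution of the form
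\[
u=\widetilde u+P_tz_1+t^{-\gamma/\alpha}h(y,\tau).
\]
By \eqref{trace} and \eqref{Pt}, $P_tz_1=t^{-\gamma/\alpha}Z(y,\tau)$ with $|Z|\le Ce^{a\tau}\langle y\rangle^{-\alpha\beta}$.

Fix $d\in(\alpha\beta,p\alpha\beta)$. Then $d<\min(\alpha,\gamma)$, and $\lambda_0=(\gamma-d)/\alpha$ lies in $(0,a)$. Let $S$ now be the perturbation of $S_-$ by $p\widetilde W^{p-1}$ on $\cB_d$, and apply Lemma \ref{lem:dich} with some $\lambda\in(\lambda_0,a)$. The source term in the equation for $h$ is
\[
\mathcal F(h)=|\widetilde W+Z+h|^p-\widetilde W^p-p\widetilde W^{p-1}h.
\]
For $\tau\le0$,
\[
|\mathcal F(0)|\le C\big(\langle y\rangle^{-\alpha}|Z|+|Z|^p\big)\le Ce^{a\tau}\langle y\rangle^{-p\alpha\beta},
\]
so $\mathcal F(0)$ belongs to $\cB_d$, with norm at most $Ce^{a\tau}$. The Lipschitz constant of $\mathcal F$ on $\cB_d$ is small when $\|Z\|_\infty+\|h\|_\infty$ is small. Hence, for $\tau_0$ sufficiently negative, the equation
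\[
h(\tau)=\int_{-\infty}^\tau S(\tau-\theta)(1-\Pi)\mathcal F(h)(\theta)\,d\theta-\int_\tau^{\tau_0}S(\tau-\theta)\Pi\mathcal F(h)(\theta)\,d\theta
\]
is solved by contraction in the unit ball of the norm $\sup_{\tau\le\tau_0}e^{-\lambda\tau}\|h(\tau)\|_{\cB_d}$.

The resulting $u$ solves the equation for $0<t\le t_0=e^{\tau_0}$, and it is bounded away from $t=0$. Moreover,
\[
t^{-\gamma/\alpha}|h|\le t^{\lambda-\lambda_0}|x|^{-d}\to0\qquad\text{as }t\to0,
\]
and $|u|\le C(|x|^{-\gamma}+|x|^{-\alpha\beta})$. So we can pass to the limit in Duhamel's formula, and $u$ is a mild solution with the datum \eqref{trace}. In particular it is positive, and it is classical for $t>0$. By the semigroup property it extends the blow-up solution as a mild solution.

Finally, $t^{\gamma/\alpha}u(t^{1/\alpha}y,t)\to\widetilde W(y)$ as $t\to0$. Different forward profiles therefore give different extensions. Taking the smallest of the $N$ values of $t_0$ completes the proof of Theorem \ref{thm:local}.\qed

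\appendix

\section{Exponential dichotomies}

\begin{lemma}\label{lem:dich}
Let $S_0$ be one of the semigroups \eqref{S0} on $\cB_d$, with $\|S_0(\tau)\|\le Ce^{\lambda_0\tau}$. Let $S$ be its perturbation by a real potential $U\in C_0(\R^n)$. For every $\lambda>\lambda_0$ outside a countable set, there are $\eps>0$ and a real finite rank projection $\Pi$ commuting with $S$, such that $S$ extends to a group on the range of $\Pi$ and
\[
\|S(\tau)(1-\Pi)\|\le Ce^{(\lambda-\eps)\tau},\qquad\|S(-\tau)\Pi\|\le Ce^{-(\lambda+\eps)\tau},\qquad\tau\ge0.
\]
\end{lemma}

\begin{proof}
The semigroup $S_0$ is strongly continuous, because $C_c^\infty$ is dense in $\cB_d$. For $\theta>0$, the smoothing property of $P_t$ and the decay of $U$ show that $US_0(\theta)$ is compact and depends continuously on $\theta$ in norm. Hence
\[
S(1)-S_0(1)=\int_0^1S(1-\theta)\,US_0(\theta)\,d\theta
\]
is compact. Outside the disc of radius $e^{\lambda_0}$, the spectrum of $S(1)$ therefore consists of isolated eigenvalues of finite algebraic multiplicity. If none of them has modulus $e^\lambda$, we let $\Pi$ be the Riesz projection onto those of larger modulus. The estimates follow from the spectral radius formula.
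\end{proof}

\end{document}
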